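\documentclass[10pt,reqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newenvironment{restate}[1]{\par\medskip\noindent{\bf #1.}\itshape}{\par\medskip}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\AC}{\mathsf{AC}^0}
\newcommand{\MOD}{\mathrm{MOD}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\title{Operator solutions of linear constraint systems\\ and sampling with shallow circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A linear constraint system over $\ZZ_p$ can have an operator solution without having a classical one. We show that this form of contextuality gives an unconditional quantum advantage over $\AC$ in a task with no input. From an inconsistent system, with an operator solution of a kind that we call normal, we build constant-depth quantum circuits on a planar grid of $N$ qubits. Their output distributions have total variation distance $1-\exp(-N^{\Omega(1)})$ from every distribution sampled by a constant-depth classical circuit of unbounded fan-in, even of size $\exp(N^{\Omega(1)})$. Earlier separations for this task assumed bounded fan-in. We construct suitable systems for every prime $p$. For $p=2$ the circuits use only Hadamard, CNOT and Toffoli gates.
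\end{abstract}

\tableofcontents

\section{Introduction}

A solution of a linear system $Ax=b$ over $\ZZ_d$ in a group $G$ assigns a $d$-torsion element $T(v)$ to each variable $v$. Elements that occur in a common equation are required to commute, and
$$
\prod_v T(v)^{A_{iv}}=J^{b_i}
$$
for a fixed central element $J$ of order $d$. Chung, Okay and Sikora \cite{COS} describe these solutions by simplicial methods. In their framework the absence of a classical solution is recorded by a cohomology class $\gamma_b$, and it forces the distributions obtained from an operator solution to be contextual. They conjectured that this never happens for odd $d$, and stressed the consequences for quantum computation. The conjecture is false. There are counterexamples in infinite dimension \cite{SZ} and, for every modulus, in finite dimension \cite{Cia,DDZ,Fre}. This leaves the question that motivated it: what computational power does an operator solution provide?

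Unconditional answers are possible for circuits of constant depth. Bravyi, Gosset and K\"onig \cite{BGK} found a search problem that shallow quantum circuits solve and shallow classical circuits of bounded fan-in do not. See \cite{BGKT,Aas} for constructions from the Mermin--Peres square and from other examples of contextuality. The separation was extended in \cite{WKST} to $\AC$, where AND and OR gates have unbounded fan-in. Very recently it was extended to $\AC[p]$, where $\MOD_p$ gates are also allowed \cite{dOH,RSF}.

In a search problem the input selects the measurements. Bravyi, Gosset and K\"onig also asked whether the advantage persists when there is no input, so that the classical circuit only has to turn random bits into a sample from one fixed distribution. Bene Watts and Parham \cite{BP} proved such a separation for circuits of bounded fan-in with a limited number of random bits. Grier, Kane, Morris, Ostuni and Wu \cite{GKMOW} obtained distance $1-e^{-\Omega(N)}$ with unlimited randomness, geometrically local quantum circuits and a standard gate set, again for bounded fan-in. To our knowledge no separation from $\AC$ samplers was known. Our main result provides one.

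\begin{restate}{Theorem \ref{thm:main}}
There is a family of constant-depth circuits of Hadamard, CNOT and Toffoli gates, acting locally on a planar grid of $N$ qubits, with the following property. For every $h$ and all large $N$, the distribution obtained by applying the circuit to $\ket{0}^{\otimes N}$ and measuring has total variation distance at least
$$
1-\exp(-N^{1/80})
$$
from the output of every $\AC$ circuit of depth $h$ and size at most $2^{N^{1/(80h)}}$, on any number of uniformly random bits.
\end{restate}

The wiring of these circuits comes from a set system chosen by the probabilistic method. A deterministic choice gives a polynomial-time uniform family, for which $N^{1/80}$ is replaced by $2^{\sqrt{\log N}}$.

The theorem is the case $p=2$ of a statement about linear systems (Theorem \ref{thm:sampling}). We call a solution in a finite $p$-group \emph{normal} if the elements in each equation lie in an abelian normal subgroup. Such a solution can be measured after teleportation without correcting the byproducts. We use this to build a one-dimensional circuit, called a \emph{chain}, in which the equations to be measured are selected by sums of control bits modulo an integer prime to $p$. The outputs of a chain satisfy a validity condition read off from the linear system. If the system has a classical solution, then a constant output is always valid. Otherwise we have the following.

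\begin{restate}{Theorem \ref{thm:search}}
Consider at least $\nu^{1/4}$ chains of arbitrary lengths, each with $\nu$ free inputs. On a uniformly random input, an $\AC[p]$ circuit of size $S$ and depth $h$ produces valid outputs for all of them with probability at most $2\exp\big(-\nu^{1/4}/(C\log S)^{h/2}\big)$.
\end{restate}

This implies a separation from $\AC[p]$ for search problems, for which the credit belongs to \cite{dOH,RSF}. We need this particular form, which allows almost all inputs to be fixed and does not depend on the number of outputs. Its proof extracts a classical solution of $Ax=b$ from low-degree polynomials that imitate a chain.

A lower bound for search does not by itself apply to sampling. A sampler may generate the control bits together with their partial sums, and then it knows which equations are measured. We prevent this by letting every control bit act on several chains, arranged so that every small set of control bits meets some chain exactly once. We then cut the space of random seeds into subcubes on which the sampler is forced to solve the search problem. The use of codes against $\AC$ samplers is due to Lovett and Viola \cite{LV}, and the decomposition follows Viola's reduction to bit-block sources \cite{Vio}.

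The method gives two further results:
\begin{itemize}
\item For every prime $p$ there is a magic square of side $2p-1$ over $\ZZ_p$ with a normal solution (Proposition \ref{pro:square}). So the construction works for odd primes as it does for $p=2$.
\item The sampling bound remains true if the classical circuit uses $\MOD_p$ gates to compute all outputs other than the control bits (Theorem \ref{thm:sampling}). We do not prove a bound for unrestricted $\AC[p]$ samplers.
\end{itemize}

\section{Linear systems}

Throughout, $p$ is a prime, $\omega=e^{2\pi i/p}$, and logarithms are to base $2$. For a linear system $(A,b)$ over $\ZZ_p$ we write $\sigma_i=\{v: A_{iv}\neq 0\}$ for the set of variables in the $i$-th equation. The system is \emph{inconsistent} if it has no solution in $\ZZ_p$.

\subsection{Normal solutions}

\begin{defn}
Let $G$ be a finite $p$-group with a central element $J$ of order $p$. A solution $T$ of $(A,b)$ in $G$ is \emph{normal} if for each $i$ the elements $gT(v)g^{-1}$, where $g\in G$ and $v\in\sigma_i$, pairwise commute.
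\end{defn}

\begin{ex}\label{ex:MP}
Consider the Mermin--Peres square \cite{Mer}
$$
\begin{matrix}
X\otimes 1&1\otimes X&X\otimes X\\
1\otimes Z&Z\otimes 1&Z\otimes Z\\
X\otimes Z&Z\otimes X&Y\otimes Y.
\end{matrix}
$$
The last column has product $J=-1$, and the other five lines have product $1$. This is a solution of an inconsistent system over $\ZZ_2$ in the real two-qubit Pauli group $D_8\ast D_8$. It is normal because conjugation changes each entry at most by a sign.
\end{ex}

For odd $p$ an inconsistent system has no solution in a Pauli group \cite{QW,COS}. Magic rectangles with solutions in other finite $p$-groups appear in \cite{DDZ}. Since we need normality, we give a separate construction.

\begin{pro}\label{pro:square}
For every prime $p$ there is an inconsistent system over $\ZZ_p$ that has a normal solution. Its equations prescribe the row and column sums of a $(2p-1)\times(2p-1)$ array.
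\end{pro}
\begin{proof}
See Appendix \ref{sec:square}.
\end{proof}

\subsection{Circuits from linear systems}

From now on we fix an inconsistent system $(A,b)$ and a normal solution $T$ in $G$. Constants may depend on these data. By adding empty equations we arrange that the number $k\geq2$ of equations is prime to $p$, and we index the equations by $\ZZ_k$.

Choose an irreducible unitary representation $\chi$ of $G$ with $\chi(J)=\omega$, for instance a constituent of the representation induced from this character of $\langle J\rangle$. Let $\Delta$ be its dimension. For a $\Delta\times\Delta$ matrix $M$ put $\ket{M}=\Delta^{-1/2}\sum_{i,j}M_{ij}\ket{i}\ket{j}$. By Schur orthogonality the operators
\begin{equation}\label{eq:povm}
\frac{\Delta^2}{|G|}\,\ket{\overline{\chi(g)}}\bra{\overline{\chi(g)}},\qquad g\in G,
\end{equation}
sum to the identity, so they define a measurement with outcomes in $G$. This is the teleportation measurement of \cite{BDMS}. We combine it with input-dependent routing, as in the garden-hose model \cite{BFSS}. Entanglement swapping was used to play the magic square game along a line in \cite{BGKT}.

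\begin{defn}
The \emph{chain} of length $L$ has input $x\in\{0,1\}^L$. It starts with a pair of registers in the maximally entangled state $\ket{\chi(1)}$ for each $(l,w)$ with $0\leq l\leq L$ and $w\in\ZZ_k$. For every $w$ it makes the following measurements.
\begin{itemize}
\item At the \emph{junction} $l$, where $1\leq l\leq L$, it applies (\ref{eq:povm}) to the right register of $(l-1,w)$ and the left register of $(l,w+x_l)$. The outcome is $g_{l,w}\in G$.
\item On the left register of $(0,w)$ it measures $\chi(gT(v)g^{-1})$ for all $g\in G$ and $v\in\sigma_w$. Writing the eigenvalues as $\omega^{f_w(g)_v}$ defines a table $f_w:G\to\ZZ_p^{\sigma_w}$.
\item On the right register of $(L,w)$ it measures $\overline{\chi(g^{-1}T(v)g)}$ for all $g\in G$ and $v\in\sigma_w$. Writing the eigenvalues as $\omega^{-f'_w(g)_v}$ defines a table $f'_w:G\to\ZZ_p^{\sigma_w}$.
\end{itemize}
\end{defn}

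The last two measurements are possible because $T$ is normal. Each measurement can be implemented exactly by a unitary on boundedly many qubits, followed by reading out these qubits. So a chain is a one-dimensional circuit of constant depth over a finite gate set.

In Example \ref{ex:MP} the outcomes $\pm g$ give the same operator in (\ref{eq:povm}), and we report a fixed one of the two. A junction then consists of controlled swaps and Bell measurements, and each line of the square can be measured using Hadamard and CNOT gates. Thus Hadamard, CNOT and Toffoli gates suffice in this case.

The \emph{strand} starting at $w$ is the sequence of pairs $(l,w_l)$, where $w_l=w+x_1+\cdots+x_l$. Its product is $\pi_w=g_{1,w_0}g_{2,w_1}\cdots g_{L,w_{L-1}}$.

\begin{defn}\label{def:valid}
An output $(g_{l,w},f_w,f'_w)$ is \emph{valid} for $x$ if the following hold for each $w$.
\begin{enumerate}
\item For every $g\in G$, both $f_w(g)$ and $f'_w(g)$ satisfy equation $w$.
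\item If the strand starting at $w$ ends at $w'=w_L$, and $gg'=\pi_w$, then $f_w(g)$ and $f'_{w'}(g')$ agree on $\sigma_w\cap\sigma_{w'}$.
\end{enumerate}
\end{defn}

\begin{pro}\label{pro:valid}
On every input a chain produces a valid output with certainty.
\end{pro}
\begin{proof}
The first condition holds because conjugates of $T$ are solutions. For the second, the measurements act on different registers, so we may perform the junctions first. Applying $\bra{\overline{M'}}$ to the two middle registers of $\ket{M}\ket{\chi(1)}$ gives $\Delta^{-1}\ket{MM'}$. Hence the two ends of the strand are left in the state $\ket{\chi(\pi_w)}$. Since $(U\otimes\overline{U'})\ket{M}=\ket{UMU'^{-1}}$ for unitaries $U$ and $U'$, this state is fixed by
$$
\chi(gT(v)g^{-1})\otimes\overline{\chi(g'^{-1}T(v)g')}
$$
whenever $gg'=\pi_w$. Therefore $f_w(g)_v=f'_{w'}(g')_v$ for $v\in\sigma_w\cap\sigma_{w'}$.
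\end{proof}

Each of $g_{l,w}$, $f_w$ and $f'_w$ is a function of boundedly many bits of the measured string $y$. We extend these functions arbitrarily to arguments in $\ZZ_p$, so that validity makes sense for strings $y$ over $\ZZ_p$.

A chain can be cut at any position $0\leq l\leq L$. The strand through $(l,0)$ starts at $i=-(x_1+\cdots+x_l)$ and ends at $j=x_{l+1}+\cdots+x_L$. Let $g$ be the product of its first $l$ outcomes and $g'$ the product of the others. The \emph{answers} at the cut are
$$
a=f_i(g)\in\ZZ_p^{\sigma_i},\qquad a'=f'_j(g')\in\ZZ_p^{\sigma_j}.
$$

\begin{lem}\label{lem:degree}
There is a constant $e$, independent of $L$, with the following properties.
\begin{enumerate}
\item The entries of $a$ are polynomials in $y$ of degree at most $e$, with coefficients depending only on $x_1,\dots,x_l$. The same holds for $a'$ with $x_{l+1},\dots,x_L$.
\item For fixed $x$, the indicator of validity is a polynomial in $y$ of degree at most $e$.
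\end{enumerate}
\end{lem}
\begin{proof}
In the group algebra $\ZZ_p[G]$ we have
$$
g_1\cdots g_l=\sum_{t\geq0}\ \sum_{s_1<\cdots<s_t}(g_{s_1}-1)\cdots(g_{s_t}-1).
$$
The augmentation ideal of a finite $p$-group is nilpotent, so the terms with $t\geq|G|$ vanish. Take the coefficient of an element $z\in G$. This expresses the indicator of $g_1\cdots g_l=z$ as a sum of functions, each depending on fewer than $|G|$ of the factors. Thus every $\ZZ_p$-valued function of boundedly many tables and boundedly many products of outcomes has bounded degree in $y$. Both claims follow, since $x_1,\dots,x_l$ determine which table and which outcomes enter $a$, and similarly for $a'$.
\end{proof}

\section{Polynomial methods}

\subsection{Classical solutions from polynomials}

Let $X=\ZZ_k^\nu$, and let $X_i$ be the set of $\xi\in X$ with coordinate sum $i$. We say that a function on $X$ has \emph{degree at most $D$} if it is a sum of functions that each depend on at most $D$ coordinates.

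\begin{defn}
A \emph{strategy} assigns to each $(\xi,\xi')\in X_i\times X_j$ two answers $a\in\ZZ_p^{\sigma_i}$ and $a'\in\ZZ_p^{\sigma_j}$. It \emph{wins} at $(\xi,\xi')$ if they satisfy equations $i$ and $j$, respectively, and agree on $\sigma_i\cap\sigma_j$. It has \emph{degree at most $D$} if the entries of $a$ have degree at most $D$ in $\xi'$ for each fixed $\xi$, and the entries of $a'$ have degree at most $D$ in $\xi$ for each fixed $\xi'$.
\end{defn}

The next proof removes the errors by multiplying with a function that vanishes on them. This device is familiar from \cite{ABFR,PS}.

\begin{lem}\label{lem:key}
There is $\epsilon_1>0$ such that, if $1\leq D\leq\epsilon_1\sqrt\nu$, every strategy of degree at most $D$ loses on at least a fraction $1/(4k^2)$ of $X\times X$.
\end{lem}
\begin{proof}
Let $F$ be a finite extension of $\ZZ_p$ containing a primitive $k$-th root of unity $\zeta$. The characters $e_\alpha(\xi)=\zeta^{\alpha\cdot\xi}$, for $\alpha\in\ZZ_k^\nu$, form a basis of $F^X$. Let $n_t(\alpha)$ be the number of coordinates of $\alpha$ equal to $t$, and put $\lambda(\alpha)=n_0(\alpha)-\max_{t\neq0}n_t(\alpha)$. Define
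$$
U=\operatorname{span}\{e_\alpha:\lambda(\alpha)>0\},\qquad W=\operatorname{span}\{e_\alpha:\lambda(\alpha)>2D\}.
$$
These spaces have three properties.
\begin{enumerate}
\item[(a)] Multiplication by a function of degree at most $D$ maps $W$ into $U$. Indeed, such a function is a combination of characters $e_\beta$ where $\beta$ has at most $D$ nonzero coordinates, and then $\lambda(\alpha+\beta)\geq\lambda(\alpha)-2D$.
\item[(b)] Restriction to $X_i$ is injective on $U$. Indeed, two distinct vectors with $\lambda>0$ do not differ by a constant vector. So they define distinct characters of $X_0$, of which $X_i$ is a coset.
\item[(c)] $\dim W\geq k^{\nu-1}/2$ if $\epsilon_1$ is small. Indeed, by symmetry $\dim W/k^{\nu-1}$ is the probability, for uniform $\alpha$, that one of the counts $n_t$ exceeds all others by more than $2D$. A difference $n_t-n_{t'}$ with $t\neq t'$ takes any given value with probability $O(1/\sqrt\nu)$. So the probability in question is $1-O(D/\sqrt\nu)$.
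\end{enumerate}
By (b) there is a linear map $\rho_i:F^X\to U$ that is the identity on $U$ and depends only on the restriction of its argument to $X_i$. We identify $F^{X\times X}$ with $F^X\otimes F^X$.

Suppose that the strategy loses at fewer than $k^{2\nu-2}/4$ points. By (c) there is a nonzero $E\in W\otimes W$ that vanishes at all of them. For $v\in\sigma_i$ let $a_{i,v}$ be the function that equals the entry $a_v$ on $X_i\times X$ and is zero elsewhere. For $v\in\sigma_j$ define $a'_{j,v}$ in the same way using $X\times X_j$. Put
$$
Y_{i,v}=(\rho_i\otimes1)(Ea_{i,v}),\qquad Y'_{j,v}=(1\otimes\rho_j)(Ea'_{j,v}).
$$
By (a), $Ea_{i,v}\in F^X\otimes U$ and $Ea'_{j,v}\in U\otimes F^X$. If $v\in\sigma_i\cap\sigma_j$, these two functions agree on $X_i\times X_j$. Hence
$$
Y_{i,v}=(\rho_i\otimes\rho_j)(Ea_{i,v})=(\rho_i\otimes\rho_j)(Ea'_{j,v})=Y'_{j,v}.
$$
It follows that $Y_v=Y_{i,v}$ does not depend on the equation $i$ containing $v$.

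On $X_i\times X$ we have $\sum_vA_{iv}Ea_{i,v}=b_iE$. Applying $\rho_i\otimes1$ gives $\sum_vA_{iv}Y_v=b_iE$ for every $i$. A $\ZZ_p$-linear functional that sends $E$ to $1$ now sends the $Y_v$ to a solution of $(A,b)$ in $\ZZ_p$. This is a contradiction.
\end{proof}

A chain \emph{with $\nu$ free inputs} is a chain of any length in which all but $\nu$ input bits have been fixed. The free inputs are always uniformly distributed, and those of different chains are independent.

\begin{pro}\label{pro:single}
Let $\delta=1/(8k^2)$. There is $\epsilon_2>0$ such that, for a chain with $\nu$ free inputs and $1\leq D\leq\epsilon_2\sqrt\nu$, every polynomial map over $\ZZ_p$ of degree at most $D$ gives an invalid output with probability at least $\delta$.
\end{pro}
\begin{proof}
By taking $\epsilon_2$ small we may assume that $\nu$ is large. Cut the chain after $\lfloor\nu/2\rfloor$ free inputs. On each side divide the free inputs into groups of $k-1$, ignoring any remainder. Call a group \emph{unary} if its bits are $1^t0^{k-1-t}$ for some $0\leq t<k$. This happens with probability $k2^{1-k}$, independently for different groups. So there is $\nu'=\Omega(\nu)$ such that, with probability at least $1/2$, each side has at least $\nu'$ unary groups.

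In this event, condition on the set of unary groups and on all bits outside the first $\nu'$ unary groups of each side. The values $t$ of the remaining groups form a uniform point $(\xi,\xi')$ of $\ZZ_k^{\nu'}\times\ZZ_k^{\nu'}$. Negate $\xi$ and add a suitable constant to one coordinate on each side. Then the ends $i,j$ of the strand at the cut are the coordinate sums of $\xi,\xi'$. By Lemma \ref{lem:degree} the answers at the cut form a strategy of degree at most $eD$. It wins whenever the output is valid, so Lemma \ref{lem:key} applies.
\end{proof}

\subsection{Products of chains}

We amplify this bound by the argument of Canetti, Halevi and Steiner for weakly verifiable puzzles \cite{CHS}, carried out with polynomials.

\begin{pro}\label{pro:product}
Let $\theta=1-\delta/2$. There is $\epsilon_3>0$ with the following property. Given $r$ chains, each with $\nu$ free inputs, and $D\geq1$ with $rD\leq\epsilon_3\sqrt\nu$, a polynomial map of degree at most $D$ gives valid outputs for all the chains with probability at most $\theta^r$.
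\end{pro}
\begin{proof}
Suppose otherwise, and let $V_j$ be the event that the $j$-th output is valid. Choose the largest $i\leq r$ for which the inputs of the first $i-1$ chains can be fixed so that $\Pr[V_i\cap\cdots\cap V_r]\geq\theta^{r-i+1}$, and fix them in this way. Put $\tau=\theta^{r-i}$. For an input $x$ of the $i$-th chain let
$$
q(x)=\Pr[V_{i+1}\cap\cdots\cap V_r\mid x],\qquad s(x)=\Pr[V_i\cap\cdots\cap V_r\mid x].
$$
Then $\EE\, s(x)\geq\theta\tau$, and $q(x)\leq\tau$ for every $x$ by the choice of $i$.

Let $K$ be a large constant integer. Draw $M=\lceil K/\tau\rceil$ independent settings of the inputs of the chains $i+1,\dots,r$. For the $l$-th setting let $P_l(x)$ be the $i$-th output and let $Q_l(x)$ be the indicator of $V_{i+1}\cap\cdots\cap V_r$. By Lemma \ref{lem:degree}, $Q_l$ has degree $O(rD)$ in $x$. The probability that some $Q_l(x)$ equals $1$, and that $P_l(x)$ is valid for the first such $l$, is
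$$
\EE\Big[s(x)\sum_{l=0}^{M-1}(1-q(x))^l\Big]\geq\theta\tau\sum_{l=0}^{M-1}(1-\tau)^l\geq\theta(1-\exp(-K)).
$$
To select this index by a polynomial, choose independent uniform $\lambda_{t,l}\in\ZZ_p$ and put
$$
P=\sum_{l=1}^MP_lQ_l\prod_{t=1}^K\Big(1-\Big(\sum_{l'<l}\lambda_{t,l'}Q_{l'}\Big)^{p-1}\Big).
$$
For the first $l$ with $Q_l(x)=1$ the product equals $1$. For each later one it vanishes except with probability $p^{-K}$. The expected number of indices with $Q_l(x)=1$ is at most $M\tau\leq K+1$. So $P(x)$ is valid with probability at least
$$
\theta(1-\exp(-K))-(K+1)p^{-K}>1-\delta.
$$
Fix the settings and the $\lambda_{t,l}$ so that this bound holds over $x$. Since $P$ has degree $O(rD)$, this contradicts Proposition \ref{pro:single} when $\epsilon_3$ is small.
\end{proof}

An $\AC$ circuit has NOT gates and AND and OR gates of unbounded fan-in. An $\AC[p]$ circuit may also have $\MOD_p$ gates, which test whether the sum of their inputs is divisible by $p$. Negated inputs are free. The size $S\geq2$ is the number of gates, including the outputs, and the depth is $h\geq1$.

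\begin{thm}\label{thm:search}
There is a constant $C$ with the following property. Consider at least $\nu^{1/4}$ chains of arbitrary lengths, each with $\nu$ free inputs. An $\AC[p]$ circuit of size $S$ and depth $h$ produces valid outputs for all of them with probability at most
$$
2\exp\big(-\nu^{1/4}/(C\log S)^{h/2}\big).
$$
\end{thm}
\begin{proof}
By Razborov and Smolensky \cite{Raz,Smo} there is a random polynomial map over $\ZZ_p$, of degree at most $D_0=((p-1)\lceil\log 4S\rceil)^h$ and with Boolean values, that on each input agrees with all outputs of the circuit with probability at least $3/4$.

Let $r=\lfloor\epsilon\nu^{1/4}/\sqrt{D_0}\rfloor$ for a small constant $\epsilon>0$. If $r=0$, the stated bound exceeds $1$ for large $C$. Otherwise keep $r$ chains and condition on the inputs of the rest. The coordinatewise majority of $O(r)$ independent copies of the random map has degree $D=O(rD_0)$, and it errs with probability at most $\theta^r$. We have $rD\leq\epsilon_3\sqrt\nu$ for small $\epsilon$. By Proposition \ref{pro:product} the circuit succeeds with probability at most $2\theta^r$. As $r\geq\epsilon\nu^{1/4}/(2\sqrt{D_0})$, this gives the claim.
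\end{proof}

\section{Distributions from linear systems}

In this section $c$ is a constant and $\kappa$ is a sufficiently large integer.

\subsection{Networks of chains}

\begin{defn}\label{def:family}
A \emph{separating family} of order $\kappa$ and degree $c$ consists of subsets $I_1,\dots,I_m$ of $[n]=\{1,\dots,n\}$ such that
\begin{enumerate}
\item $\kappa^{20}\leq n\leq\kappa^{(\log\kappa)/100}$ and $m=cn/\kappa^{10}$,
\item each point lies in exactly $c$ sets, and each set has at most $2\kappa^{10}$ points,
\item each $B\subset[n]$ with $1\leq|B|\leq\kappa$ meets some $I_j$ in exactly one point.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:family}
For all large $\kappa$ there is a separating family of order $\kappa$ and degree $5$ with $n=\kappa^{20}$. For a larger absolute constant $c$, a separating family of order $\kappa$ and degree $c$, on a suitable number $n$ of points, can be constructed deterministically in time polynomial in $n$.
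\end{lem}
\begin{proof}
See Appendix \ref{sec:family}.
\end{proof}

Given a separating family, we build a circuit on the grid $[n]\times\{0,\dots,m\}$. At the site $(i,0)$ a \emph{control qubit} is prepared in the state $\ket{+}$. For each $j$ consider the walk that runs along row $j$ and, at each column $i\in I_j$, goes down to $(i,0)$ and returns. We lay a chain along this walk, with one junction for each visit to a site. The junction at $(i,0)$ takes the control qubit there as its input. All other junctions have input $0$. Finally every qubit is measured.

Each site is visited at most $2c+2$ times. So each site holds boundedly many qubits, all gates act within a site or between adjacent sites, and the depth is constant. Replacing sites by bounded patches and inserting swaps gives a constant-depth circuit acting on neighbouring qubits of a planar grid, with $N=O(nm)$ qubits.

Let $\mathcal D$ be its output distribution. The control qubits are used only as controls in the computational basis. Therefore under $\mathcal D$ the control string $x\in\{0,1\}^n$ is uniform, and by Proposition \ref{pro:valid} the output of every chain is valid for its input. These are the only properties of $\mathcal D$ that we use.

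\subsection{Block decompositions}

Let $\phi:\{0,1\}^M\to\{0,1\}^n$ be a map. We call its input coordinates \emph{seeds}.

\begin{defn}
A string $x$ is \emph{light} if $\Pr_u[\phi(u)=x]\leq2^{-n/2}$. A subcube $Q\subset\{0,1\}^M$ is \emph{good} if there are pairwise disjoint \emph{blocks} $B_s\subset[n]$, one for each free seed $s$ of $Q$, such that
\begin{itemize}
\item at every point of $Q$, flipping $s$ flips exactly the bits of $\phi$ in $B_s$,
\item all blocks have size at most $\kappa$, and at least $n/\kappa^4$ of them are nonempty.
\end{itemize}
\end{defn}

We use four known results. In the first two, $R\subset[M]$ contains each seed independently with probability $\eta$.
\begin{itemize}
\item \emph{Multi-output switching lemma} (\cite[Section 2]{WKST}, refining work of H{\aa}stad and Rossman). There is an absolute constant $C$ such that the following holds for all positive integers $q,t$. Let $\phi$ be computed by an $\AC$ circuit of size at most $S$ and depth at most $h$, and let $\eta\leq n^{-1/q}(C\log S)^{-h}$. Fix the seeds outside $R$ uniformly at random. Except with probability $S2^{-t}$, there is a decision tree of depth at most $2t$ at each leaf of which every bit of $\phi$ is computed by a decision tree of depth at most $q$.
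\item \emph{Small-set expansion} \cite[Chapter 9]{OD}. Let $u$ be uniform and let $u'$ be obtained by resampling the seeds in $R$. For a set of density $\mu$, the probability that it contains both $u$ and $u'$ is at most $\mu^{2/(2-\eta)}\leq\mu^{1+\eta/2}$.
\item \emph{Poincar\'e inequality} \cite[Chapter 2]{OD}. For a Boolean function $\psi$, the expected number of seeds whose flip changes $\psi(u)$ is at least $\min(\Pr[\psi=0],\Pr[\psi=1])$.
\item \emph{Bounded differences} \cite{McD}. Suppose a function of $M'$ independent bits changes by at most $\lambda$ when one bit is flipped. Then it deviates from its mean by at least $z$ in a given direction with probability at most $\exp(-2z^2/(M'\lambda^2))$.
\end{itemize}

The following lemma is a version of the decomposition in \cite{Vio}, with exponentially small error and no assumption on the entropy of $\phi$.

\begin{lem}\label{lem:blocks}
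Let $n$ and $\kappa$ be as in Definition \ref{def:family}. Let $\phi$ be computed by an $\AC$ circuit of size at most $S$ and depth at most $h$, where $(C\log S)^h\leq\kappa^{0.4}$. Then $\{0,1\}^M$ has a partition into subcubes such that, for uniform $u$,
$$
\Pr[\phi(u)\text{ is light and the subcube containing $u$ is not good}]\leq\exp(-\kappa).
$$
\end{lem}
\begin{proof}
It suffices to construct a random partition that satisfies the bound on average. Put
$$
q=\lceil\sqrt{\log n}\,\rceil,\qquad \ell=2^q,\qquad\eta=\kappa^{-1/2},\qquad t=\lceil n/\kappa\rceil.
$$
Since $\sqrt{\log n}\leq(\log\kappa)/10$, we have $n^{1/q}\leq\kappa^{0.1}$ and $\ell\leq2\kappa^{0.1}$. In particular the switching lemma applies. For a subcube $Q$ write $\mu_Q(x)$ for the fraction of its points that $\phi$ sends to $x$.

\emph{Step 1: reduction to local maps.} Choose $R$ and partition the cube by the values of the seeds outside $R$. Let $Q_1$ be the cell containing $u$. Apply small-set expansion to the preimage of each light string and sum. This gives
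$$
\EE\big[\mathbf 1_{\phi(u)\text{ light}}\cdot\mu_{Q_1}(\phi(u))\big]\leq2^{-\eta n/4}.
$$
So, except with probability $2^{-\eta n/8}$, if $\phi(u)$ is light then $\mu_{Q_1}(\phi(u))\leq2^{-\eta n/8}$.

The cells on which the switching lemma fails have expected total measure at most $S2^{-t}$, and we leave them as they are. Subdivide every other cell by its decision tree. On a leaf, each bit of $\phi$ depends on at most $\ell$ seeds. Hence there are at most $\ell n/\kappa$ seeds on which more than $\kappa$ bits depend. Subdivide again by the values of these seeds. The resulting cell $Q$ containing $u$ has codimension at most $2t+\ell n/\kappa=o(\eta n)$ in $Q_1$. Outside the two exceptional events, if $\phi(u)$ is light then
\begin{equation}\label{eq:small}
\mu_Q(\phi(u))\leq2^{-\eta n/9}.
\end{equation}

Now fix such a cell $Q$ and let $u$ be uniform in $Q$. At most $\ell n$ seeds are relevant, and each affects at most $\kappa$ bits. Let $x^*$ consist of the most likely value of each bit of $\phi(u)$, and let $\tau$ be the expected Hamming distance from $\phi(u)$ to $x^*$.

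\emph{Step 2: cells with $\tau\leq n/\kappa$.} By bounded differences, the distance exceeds $2n/\kappa$ with probability at most $\exp(-n/\kappa^5)$. The ball of this radius contains at most $(n+1)^{2n/\kappa}=2^{o(\eta n)}$ strings. So (\ref{eq:small}) holds with probability at most $\exp(-n/\kappa^5)+2^{-\eta n/10}$. We leave these cells as they are.

\emph{Step 3: cells with $\tau>n/\kappa$.} Call a free seed \emph{sensitive} at $u$ if flipping it changes $\phi(u)$. Sum the Poincar\'e inequality over the bits of $\phi$. As one seed affects at most $\kappa$ bits, the expected number of sensitive seeds is at least $n/\kappa^2$.

Colour the relevant seeds greedily with at most $\ell\kappa$ colours, so that no bit depends on two seeds of the same colour. For some colour the expected number of sensitive seeds is at least $n/(\ell\kappa^3)$. Flipping one seed changes this number by at most $\ell\kappa$. Hence the number is below $n/\kappa^4$ with probability at most
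$$
\exp\big(-n/(2\ell^5\kappa^8)\big)\leq\exp(-n/\kappa^9).
$$
Subdivide $Q$ by the values of all seeds that are not of this colour. On the cell containing $u$, each bit of $\phi$ depends on at most one free seed. Let $B_s$ be the set of bits that depend on $s$. These sets are disjoint and have size at most $\kappa$, and $B_s$ is nonempty exactly when $s$ is sensitive at $u$. So this cell is good except with probability $\exp(-n/\kappa^9)$.

Since $n\geq\kappa^{20}$ and $\log S\leq\kappa^{0.4}$, the exceptional probabilities add up to less than $\exp(-\kappa)$.
\end{proof}

\subsection{The lower bound for sampling}

We take $C$ large enough for both Theorem \ref{thm:search} and Lemma \ref{lem:blocks}.

\begin{thm}\label{thm:sampling}
Let $\mathcal D$ be the distribution associated to a normal solution of an inconsistent system over $\ZZ_p$ and a separating family of large order $\kappa$. Consider an $\AC[p]$ circuit of size $S$ and depth $h$, with $(C\log S)^h\leq\kappa^{0.4}$, in which the $n$ control bits are computed without $\MOD_p$ gates. Its output on uniformly random seeds has total variation distance at least $1-\exp(-\sqrt\kappa)$ from $\mathcal D$.
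\end{thm}
\begin{proof}
Let $\phi$ be the part of the circuit that computes the control string. Let $\mathcal E$ be the set of outputs in which the control string is light and all chains are valid. At most $2^{n/2}$ strings are not light, so $\mathcal D(\mathcal E)\geq1-2^{-n/2}$. We show that the classical circuit rarely lands in $\mathcal E$.

Let $Q$ be a good subcube. For each nonempty block $B_s$ choose $j(s)$ with $|B_s\cap I_{j(s)}|=1$. Select each index $j\in[m]$ independently with probability $1/(2c\kappa)$. Say that $s$ \emph{survives} if $j(s)$ is selected and no other $j$ with $I_j\cap B_s\neq\emptyset$ is selected. A block meets at most $c\kappa$ sets, so $s$ survives with probability at least $1/(4c\kappa)$. Fix a selection with at least $n/(4c\kappa^5)$ survivors.

Assign each survivor $s$ to the index $j(s)$. The indices with fewer than $\kappa^4$ survivors account for at most $m\kappa^4=cn/\kappa^6$ of them. Since the blocks are disjoint, no index has more than $2\kappa^{10}$. So the number of indices with at least $\kappa^4$ survivors is at least $n/(16c\kappa^{15})\geq\kappa$. Keep $\kappa$ of these indices and $\kappa^4$ survivors for each, and fix all other seeds of $Q$ arbitrarily.

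Each remaining seed flips exactly one input bit of its own chain, and no input bit of the other chains that we kept. Distinct seeds flip distinct bits. After negating some of the seeds, we therefore have $\kappa$ chains with $\nu=\kappa^4$ free inputs each, and these inputs are the seeds themselves. By Theorem \ref{thm:search} their outputs are all valid with probability at most $2\exp(-\kappa^{0.8})$. Averaging over the fixed seeds gives the same bound on $Q$.

By Lemma \ref{lem:blocks} the classical output lies in $\mathcal E$ with probability at most $\exp(-\kappa)+2\exp(-\kappa^{0.8})$. Comparing with $\mathcal D(\mathcal E)$ proves the theorem.
\end{proof}

\begin{thm}\label{thm:main}
Let $\beta=N^{1/80}$. There is an infinite family of constant-depth circuits of Hadamard, CNOT and Toffoli gates, acting locally on a planar grid of $N$ qubits, with the following property. For every $h$ and all large $N$, the output distribution on $\ket{0}^{\otimes N}$ has total variation distance at least $1-\exp(-\beta)$ from the output of every $\AC$ circuit of depth $h$ and size at most $2^{\beta^{1/h}}$ on uniformly random bits.

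With $\beta=2^{\sqrt{\log N}}$ the same holds for a polynomial-time uniform family.
\end{thm}
\begin{proof}
Apply Theorem \ref{thm:sampling} to Example \ref{ex:MP}. For the first family in Lemma \ref{lem:family} we have $N=O(\kappa^{30})$, so $\kappa^{0.4}=\Omega(N^{1/75})$. For the second we have $N=O(n^2)$ and $\log\kappa\geq10\sqrt{\log n}$, so $\kappa^{0.4}\geq2^{2\sqrt{\log N}}$ for large $N$. In both cases $(C\log S)^h\leq C^h\beta\leq\kappa^{0.4}$ and $\sqrt\kappa\geq\beta$ once $N$ is large.
\end{proof}

By Proposition \ref{pro:square}, the same bounds are attained by circuits that come from a linear system over $\ZZ_p$ for any prime $p$, with a finite gate set depending on $p$.

\appendix

\section{Proof of Proposition \ref{pro:square}}\label{sec:square}

We first define two finite commutative rings. Put $s=y_1+\cdots+y_{p-1}$. Let $R_1$ be the quotient of $\ZZ_p[y_1,\dots,y_{p-1}]$ by the elements $sy_i^2$ and all monomials of degree $p+1$. Then $s^p\neq0$ in $R_1$. Otherwise, by homogeneity and cancellation of $s$, the polynomial $s^{p-1}$ would lie in the ideal generated by the $y_i^2$. But its coefficient of $y_1\cdots y_{p-1}$ is $(p-1)!\neq0$.

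Let $e_l$ be the $l$-th elementary symmetric polynomial in $t_1,\dots,t_{2p-1}$. Let $R_2$ be the quotient of $\ZZ_p[t_1,\dots,t_{2p-1}]$ by $e_1$ and the $t_j^2$. For $1\leq l<p$ we have $e_l=e_1^l/l!=0$ in $R_2$. To see that $e_p\neq0$, consider the functional that sums the coefficients of the squarefree monomials of degree $p$. It kills $e_1$ times any squarefree monomial of degree $p-1$, since this product has $p$ squarefree terms. So it descends to $R_2$, and it sends $e_p$ to $\binom{2p-1}{p}\equiv1\pmod p$.

Put $\Lambda=R_1\otimes_{\ZZ_p}R_2$, and choose a linear functional $\lambda:\Lambda\to\ZZ_p$ with $\lambda(s^pe_p)=1$. Let $\mathfrak n$ be the algebra of strictly upper triangular $(p+1)\times(p+1)$ matrices over $\Lambda$. Write $E_{l,l'}$ for the matrix units, and put $U=\sum_{l=1}^pE_{l,l+1}$ and $E=U^p=E_{1,p+1}$. The subalgebra $\mathcal B=U\Lambda[U]+s\mathfrak n$ is nilpotent. So $1+\mathcal B$ is a finite $p$-group, and $1+\Lambda E$ is a central subgroup. Define
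$$
G=(1+\mathcal B)/(1+(\ker\lambda)E),
$$
and let $J$ be the class of $1+s^pe_pE$. It is central of order $p$.

Consider the $2p-1$ elements
$$
a_i=y_iU\quad(1\leq i\leq p-1),\qquad a_{p-1+l}=-sE_{l,l+1}\quad(1\leq l\leq p)
$$
of $\mathcal B$. They satisfy $\sum_ia_i=0$, $a_i^p\in\Lambda E$ and $\sum_ia_i^p=s^pE$. Put
$$
T_{ij}=1+t_ja_i,\qquad1\leq i,j\leq2p-1.
$$
Since $t_j^2=0$, each $T_{ij}$ is $p$-torsion and
$$
\prod_iT_{ij}=1+t_j\sum_ia_i=1,\qquad\prod_jT_{ij}=\sum_{l\geq0}e_la_i^l=1+e_pa_i^p.
$$
In $G$ the product of row $i$ is therefore $J^{b_i}$ for some $b_i\in\ZZ_p$, and $\sum_ib_i=\lambda(s^pe_p)=1$. The system that prescribes row sums $b_i$ and column sums $0$ is inconsistent.

It remains to prove normality, which includes commutativity within each row and column. There are three cases.
\begin{itemize}
\item Conjugates of entries of column $j$ lie in $1+t_j\mathfrak n$. This group is abelian because $t_j^2=0$.
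\item Let $i<p$. Modulo $s\mathfrak n$ every element of $1+\mathcal B$ commutes with $U$. So conjugates of entries of row $i$ have the form $1+t_jy_i(U+sM)$ with $M\in\mathfrak n$. The additive commutator of two such matrices lies in $sy_i^2\mathfrak n=0$.
\item Conjugates of $E_{l,l+1}$ by upper triangular matrices are supported on the rows $1,\dots,l$ and the columns $l+1,\dots,p+1$. The product of two such matrices is zero. So conjugates of entries of row $p-1+l$ commute.
\end{itemize}
Thus the $T_{ij}$ form a normal solution in $G$. \qed

\section{Proof of Lemma \ref{lem:family}}\label{sec:family}

Both constructions are standard in the theory of expander codes.

For the first, let $n=\kappa^{20}$. Take five independent uniformly random maps $[n]\to[\kappa^{10}]$, and let the $I_j$ be their fibres. By the Chernoff bound, with probability $1-o(1)$ every fibre has at most $2\kappa^{10}$ points. Let $B$ have size $t\leq\kappa$, and reveal the values of one of the maps on $B$ in turn. If no fibre meets $B$ exactly once, then at least $t/2$ of these values repeat an earlier one. This has probability at most $2^t(\kappa/\kappa^{10})^{t/2}$. So the third condition of Definition \ref{def:family} fails with probability at most
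$$
\sum_{t\geq1}n^t\big(2\kappa^{-9/2}\big)^{5t}=\sum_{t\geq1}\big(32\kappa^{-5/2}\big)^t=o(1).
$$

For the second we make no attempt to optimize constants. Let
$$
c=2^{3001}+1,\qquad r=\lfloor(\log\kappa)/3000\rfloor,\qquad n=\kappa^{30r},\qquad m=cn/\kappa^{10}.
$$
The first condition holds for large $\kappa$. Start with $m$ empty sets and add the points one at a time. Put each new point into $c$ sets that have fewer than $2\kappa^{10}$ points and are pairwise at distance more than $4r$ in the current bipartite incidence graph. At every stage at least $m/2$ sets have fewer than $2\kappa^{10}$ points. At most $2(2c\kappa^{10})^{2r}\leq\kappa^{21r}$ sets lie within distance $4r$ of a given one. Since $c\kappa^{21r}<m/2$, the $c$ sets can be chosen greedily, in polynomial time. The final incidence graph has no cycle of length at most $4r$.

Suppose that no set meets a nonempty $B\subset[n]$ exactly once. Consider the subgraph spanned by $B$ and the sets that meet it. Here points have degree $c$ and sets have degree at least $2$. The ball of radius $2r$ around a point is a tree, so $|B|\geq(c-1)^r=2^{3001r}>\kappa$ for large $\kappa$. This proves the third condition. \qed

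\end{document}
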